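\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=20truemm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rmk}{Remark}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\DD}{\mathcal D}
\newcommand{\XX}{\mathcal X}
\newcommand{\EE}{\mathcal E}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\rev}{\operatorname{rev}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}

\begin{document}
\title{Absolute Continuity in the Finite $q$-Gaussian Chaos\\ and for Variables with a Conjugate System}
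\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for all $-1<q<1$, every non-constant self-adjoint element of the finite $q$-Gaussian chaos over a Hilbert space of any dimension has an absolutely continuous distribution. For $q=0$ this is the free analogue of Shigekawa's theorem. The proof uses a dimension-free form of the series for the conjugate variables found in \cite{MS23,Ya23}. We also prove absolute continuity for non-constant self-adjoint polynomials in any tuple with finite free Fisher information, such as a twisted Gaussian family, and in free variables with absolutely continuous distributions.
\end{abstract}

\section{Introduction}
A theorem of Shigekawa \cite{Sh80} says that a non-constant finite sum of multiple Wiener--It\^o integrals has a density. Multiple integrals also exist for free Brownian motion, where they are the Wigner integrals of Biane and Speicher \cite{BiS98}, and more generally for the $q$-Brownian motion \cite{BKS97} attached to the relations
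$$a_ia_j^*-q\,a_j^*a_i=\delta_{ij},\qquad -1<q<1.$$
In Fock space terms, the $n$-fold integral of a kernel $f_n\in\HH^{\otimes n}$ is its Wick product $W(f_n)$, a bounded operator in the $q$-Gaussian algebra. Finite sums of these operators form the \emph{finite chaos}. When $\dim\HH<\infty$ they are the polynomials in a $q$-Gaussian family, whose distributions are the limiting spectral distributions of several random matrix models \cite{PS19,CC26}.

The regularity of such distributions has been studied in three settings. For free variables, Shlyakhtenko and Skoufranis \cite{SS15} showed that non-constant self-adjoint polynomials in atomless variables have no atoms. For finitely many semicircular variables they also showed that the Cauchy transform is algebraic, which gives a density. For general marginals, Belinschi \cite{Be08} excluded a singular continuous part for the sum of two non-constant free variables.

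For tuples with finite free Fisher information \cite{Vo98}, atoms were excluded by Charlesworth and Shlyakhtenko \cite{CS16} and by Mai, Speicher and Weber \cite{MSW17}. Under stronger assumptions \cite{CS16} shows that the distribution is not purely singular, and Banna and Mai \cite{BM20} proved that the distribution function is always H\"older continuous. Finite $q$-Gaussian families have finite free Fisher information by Miyagawa and Speicher \cite{MS23}, and so do their Yang--Baxter deformations by Yang \cite{Ya23}.

For the finite Wigner chaos, Mai \cite{Ma15} proved the absence of atoms, as a first step towards a free version of Shigekawa's theorem. In each setting the general results allow a singular continuous part, and to our knowledge the existence of a density has remained open. We prove it in all three.

\begin{thmA}
Let $-1<q<1$, and let $\HH$ be the complexification of a real Hilbert space of any dimension. If $f_k\in\HH^{\otimes k}$ and $Y=\sum_{k=0}^nW(f_k)$ is self-adjoint and not a scalar, then the distribution of $Y$ is absolutely continuous.
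\end{thmA}

\begin{thmB}
Let $X=(X_1,\dots,X_d)$ be self-adjoint elements of a tracial von Neumann algebra. Assume either that $X$ has finite free Fisher information, or that the $X_i$ are free with absolutely continuous distributions. Then, for every self-adjoint $P\in M_N(\CC\langle x_1,\dots,x_d\rangle)$, the distribution of $P(X)$ has no singular continuous part. If $N=1$ and $P$ is not constant, it is absolutely continuous.
\end{thmB}

Both proofs begin by differentiating the resolvent $R(z)=(z-Y)^{-1}$, which gives $\nabla R=R(\nabla Y)R$. By a theorem of Poltoratski \cite{Po94}, the quotient $R(z)/\tau(R(z))$ has a limit $\omega_s$ at almost every point $s$ of the singular spectrum. Since one side of the identity is linear in $R$ and the other quadratic, $\omega_s(\nabla Y)\omega_s=0$. In this sense $s$ is a critical value of $Y$. An algebraic form of Sard's lemma then shows that there are only countably many critical values.

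The last step needs the two copies of $\omega_s$ to be decoupled. In a $q$-Gaussian algebra they are coupled, by the contractions which pass over the differentiated letter. In finite dimension the conjugate variables $\Xi_i$ undo these contractions. For the twist $q\cdot\mathrm{flip}$, the main formula of \cite{Ya23} says that for words $u,v$ of length $m$,
\begin{equation}\label{conj}
\langle\Xi_i,u\otimes\xi\otimes v\rangle_q=(-1)^mq^{m(m+1)/2}\langle e_i,\xi\rangle\sum_{\sigma\in S_m}q^{\inv(\sigma)}\prod_{k=1}^m\langle\bar u_k,v_{\sigma(k)}\rangle .
\end{equation}
It is obtained there by inverting Wick's formula around a marked singleton, and the factor $q^{m(m+1)/2}$ makes the series converge. This is the idea we borrow. In infinite dimension \eqref{conj} contains traces of Hilbert--Schmidt kernels, so for $q\ne0$ there are no conjugate variables. However, the same series converges on \emph{trace class} kernels, with bounds independent of the dimension, and it does so with the singleton replaced by a block of any length (Proposition \ref{inversion}). An induction over these blocks shows that, after trivial solutions are removed, the kernels we meet are of trace class.

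Section 2 recalls the finite chaos and the boundary behaviour of Cauchy transforms. In Section 3 we invert Wick's formula around a marked block, and in Section 4 we use the inversion to solve the equation $\alpha U\beta=0$. Theorem A is proved in Section 5. Section 6, which depends only on Subsection 2.3, contains the proof of Theorem B and some examples.

\section{Preliminary}
\subsection{The $q$-Fock space and the finite chaos}
Fix $-1<q<1$ and a real Hilbert space $H$ with complexification $\HH$. A finite family of kernels involves only a separable subspace of $H$, so we assume that $H$ is separable. Elementary tensors are called words and their factors letters. The symbols $\|\cdot\|$ and $\perp$ refer to the usual Hilbert space structure of $\HH^{\otimes n}$. The $q$-inner product is $\langle f,g\rangle_q=\langle f,P_ng\rangle$, where $P_n=\sum_{\sigma\in S_n}q^{\inv(\sigma)}\sigma$.

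Let $(M,\tau)$ be the $q$-Gaussian algebra of $H$ with its vacuum trace \cite{BKS97}. Then $L^2(M)$ is the $q$-Fock space, and $W(f)\in M$ is determined by $W(f)\Omega=f$. Orthogonal transformations of $H$ induce automorphisms of $M$, acting letter by letter on Wick products.

Put $\Delta_{k,l}=\sum_\sigma q^{\inv(\sigma)}\sigma$, where $\sigma$ runs over the permutations which move $k$ of $k+l$ letters to the front and preserve the order within both groups. Then $P_{k+l}=(P_k\otimes P_l)\Delta_{k,l}$, so $\Delta_{k,l}$ is the adjoint of concatenation for the $q$-inner products. By \cite{Bo98,Bo99} (see also \cite{No04}), there are $\kappa,C_q\geq1$ depending only on $q$ such that for $f\in\HH^{\otimes n}$,
\begin{gather}
\kappa^{-n}\|f\|\leq\|f\|_q\leq\kappa^n\|f\|,\qquad P_{k+l}\leq C_q\,P_k\otimes P_l,\label{norms}\\
\|W(f)\|_M\leq C_q^{3/2}(n+1)\|f\|_q.\label{haagerup}
\end{gather}
In particular $\Delta_{k,l}$ has norm at most $C_q^{1/2}$ when each group of letters carries its $q$-norm.

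We write $[f,g]=\tau(W(f)W(g))=\langle f^*,g\rangle_q$, where $*$ reverses a word and conjugates its letters. This bilinear form vanishes on words of different lengths. We abbreviate the sum of all the splittings $\Delta_{k,l}a$ of a tensor $a$ by $\sum a'\otimes a''$, and the iterated splitting by $\sum a'\otimes a''\otimes a'''$. Then
\begin{equation}\label{duality}
[u\otimes v,b]=\sum[v,b'][u,b''].
\end{equation}
The product formula of \cite{EP03} is $W(a)W(b)=\sum[a'',b']W(a'\otimes b'')$. Applying it twice gives (see also \cite{CIW21})
\begin{equation}\label{triple}
W(a)W(u)W(b)=\sum q^{|a''||u''|}\,[a''',u']\,[u''',b']\,[a'',b'']\;W(a'\otimes u''\otimes b'''),
\end{equation}
where $|\cdot|$ denotes length.

From now on we identify $f$ with $W(f)$. Put $\PP_n=\bigoplus_{k\leq n}\HH^{\otimes k}$. The finite chaos $\PP=\bigcup_n\PP_n$ is a $*$-subalgebra of $M$, whose product we write as $fg$. For $f\in\PP_m$ and $g\in\PP_n$ we have $fg\in\PP_{m+n}$ and
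\begin{equation}\label{leading}
(fg)_{m+n}=f_m\otimes g_n.
\end{equation}

\subsection{A space of distributions}
Fix $0<\rho<1$ with $\rho^2\geq|q|$. Let $\DD$ be the Hilbert space of sequences $\alpha=(\alpha_k)$, $\alpha_k\in\HH^{\otimes k}$, with
$$\|\alpha\|_\DD^2=\sum_{k\geq0}\rho^{2k}\|\alpha_k\|_q^2<\infty .$$
It contains $L^2(M)$, and $\PP$ is dense in it. Multiplication by $f\in\PP_n$ is bounded on $L^2(M)$ and changes the degree by at most $n$. Hence $\DD$ is a $\PP$-bimodule, and the products $\DD\times\PP_n\to\DD$ and $\PP_n\times\DD\to\DD$ are bounded. The functional $\tau(\alpha)=\alpha_0$ satisfies $\tau(\alpha f)=\tau(f\alpha)$, and the functionals $\tau(f\,\cdot)$, $f\in\PP$, are dense in $\DD^*$. By duality, \eqref{haagerup} gives $\|x_k\|_q\leq C_q^{3/2}(k+1)\tau(|x|)$ for $x\in M$. Therefore
\begin{equation}\label{L1}
\|x\|_\DD\leq C\,\tau(|x|),\qquad x\in M.
\end{equation}

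\subsection{Cauchy transforms on the singular spectrum}
Let $\mu$ be a probability measure on $\RR$ with singular part $\mu_\sing$, atoms included. For an integrable function $g$, put
$$G_g(z)=\int\frac{g(t)}{z-t}\,d\mu(t),\qquad G=G_1.$$
It is classical that $|G(s+i\varepsilon)|\to\infty$ as $\varepsilon\downarrow0$, for $\mu_\sing$-almost every $s$.

\begin{thm}[\cite{Po94}, see also \cite{JL04}]\label{polt}
If $g\in L^1(\mu)$, then $G_g(s+i\varepsilon)/G(s+i\varepsilon)\to g(s)$ as $\varepsilon\downarrow0$, for $\mu_\sing$-almost every $s$.
\end{thm}

Vector-valued versions are studied in \cite{KP06}. The one we need follows by Gaussian randomization.

\begin{cor}\label{vpolt}
Let $\KK$ be a separable Hilbert space and $g\in L^2(\mu;\KK)$. Then $G_g(s+i/n)/G(s+i/n)\to g(s)$ in norm, for $\mu_\sing$-almost every $s$.
\end{cor}
\begin{proof}
Let $\gamma$ be a linear isometry of $\KK$ onto a space of centred complex Gaussian random variables. The process $t\mapsto\gamma(g(t))$ has a jointly measurable version, with almost every path in $L^2(\mu)$. Apply Theorem \ref{polt} to these paths. By Fubini's theorem, for $\mu_\sing$-almost every $s$ the Gaussian variables
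$$\gamma\big(G_g(s+i/n)/G(s+i/n)-g(s)\big)$$
tend to $0$ almost surely. Hence their variances tend to $0$.
\end{proof}

\section{Wick Products Around a Marked Block}
\subsection{The operators $L_j[\alpha,\beta]$}
Let $\XX_{a,b}=\HH^{\otimes a}\boxtimes\HH^{\otimes b}$. This is the Hilbert tensor product, and the symbol $\boxtimes$ records the position of a mark. Put
$$\XX_n=\bigoplus_{a+b\leq n}\XX_{a,b},\qquad \XX=\bigcup_n\XX_n,\qquad\widehat\XX=\prod_{a,b}\XX_{a,b}.$$
The last space has the product topology and projections $\pr_{a,b}$ and $\pr_n$ onto $\XX_{a,b}$ and $\XX_n$.

Adjoin to $H$ an orthogonal unit vector $e_0$. For $j\geq1$, embed $\XX$ in the finite chaos of $H\oplus\RR e_0$ by $W_j(f\boxtimes g)=W(f\otimes e_0^{\otimes j}\otimes g)$. In \eqref{triple}, a letter $e_0$ cannot be contracted with a letter from $\HH$. So for $\alpha,\beta\in\PP$ there is an operator $L_j[\alpha,\beta]$ on $\XX$ such that
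$$\alpha\,W_j(U)\,\beta=W_j\big(L_j[\alpha,\beta]U\big).$$
We will estimate it in the Hilbert--Schmidt norm and in the trace norm at once.

\begin{defn}
Let $\KK,\KK'$ be auxiliary Hilbert spaces and $U\in\XX_n\otimes\KK\otimes\KK'$. We write $\|U\|_2$ for the Hilbert space norm, and $\|U\|_1\in[0,\infty]$ for the sum over $a,b$ of the projective tensor norms of
$$U_{a,b}\in(\HH^{\otimes a}\otimes\KK)\boxtimes(\KK'\otimes\HH^{\otimes b}).$$
We call $U$ \emph{nuclear} if $\|U\|_1<\infty$. For a bounded operator $S:\XX_n\to\XX_m$, let $\|S\|_\reg$ be the least constant such that $\|(S\otimes1)U\|_p\leq\|S\|_\reg\|U\|_p$ for $p=1,2$ and all $\KK,\KK',U$. We call $S$ \emph{regular} if this constant is finite. The same terms apply to finite direct sums of the spaces $\XX_n$.
\end{defn}

The regular operators on $\XX_n$ form a Banach algebra. An operator $A\boxtimes B$ between two of the spaces $\XX_{a,b}$ has regular norm at most $\|A\|\|B\|$. If $V\in\XX_m$ is nuclear and $\phi$ is a bounded functional on the Hilbert space $\XX_n$, then
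\begin{equation}\label{rankone}
\|\phi(\cdot)V\|_\reg\leq\|\phi\|\,\|V\|_1 .
\end{equation}
Indeed, take a Schmidt decomposition $\sum_ks_k\phi_k\boxtimes\psi_k$ of $\phi$ on $\XX_{a,b}$. Then $\phi\otimes1$ maps $f\boxtimes g$ to $\sum_ks_kf_k\boxtimes g_k$, where $s_k\leq\|\phi\|$, $\sum\|f_k\|^2\leq\|f\|^2$ and $\sum\|g_k\|^2\leq\|g\|^2$.

\begin{lem}\label{continuity}
There are constants $A_n$ such that, for all $j\geq1$ and $\alpha,\beta\in\PP$,
$$\big\|\pr_{k,l}L_j[\alpha,\beta]\big|_{\XX_n}\big\|_\reg\leq A_n(\kappa/\rho)^{k+l}\|\alpha\|_\DD\|\beta\|_\DD .$$
\end{lem}
\begin{proof}
Let $U\in\XX_{a,b}\otimes\KK\otimes\KK'$ with $a+b\leq n$. In \eqref{triple}, fix the disjoint sets $A$ and $B$ of positions in $U$ which are contracted with $\alpha$ and with $\beta$. There are at most $3^n$ choices. The bidegree $(k,l)$ then determines the lengths $k'\leq k$ of $\alpha'$ and $l'\leq l$ of $\beta'''$. Only $m=|\alpha''|=|\beta''|$ remains free. The marked block survives, so the weight of the term has modulus at most $|q|^m\leq\rho^{2m}$.

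Expand the letters of $U$ in positions $A$ and $B$ in orthonormal bases of words $(e_\lambda)$ and $(e_\nu)$, and call the coefficients $U_{\lambda\nu}$. Let $(\zeta_\gamma)$ be an orthonormal basis of the $q$-Fock space consisting of homogeneous vectors. With $m=|\zeta_\gamma|$, put
$$x_{\gamma\lambda}=\rho^m\sum[\alpha'',\zeta_\gamma][\alpha''',e_\lambda]\,\alpha'\in\HH^{\otimes k'},\qquad
y_{\gamma\nu}=\rho^m\sum[e_\nu,\beta']\langle\zeta_\gamma,\beta''\rangle_q\,\beta'''\in\HH^{\otimes l'}.$$
The contribution of $(A,B)$ is
\begin{equation}\label{triangle}
\sum_{\gamma,\lambda,\nu}\epsilon_\gamma\;x_{\gamma\lambda}\otimes U_{\lambda\nu}\otimes y_{\gamma\nu},\qquad|\epsilon_\gamma|\leq1 .
\end{equation}
By \eqref{norms},
$$\sum_{\gamma,\lambda}\|x_{\gamma\lambda}\|^2\leq C_q^2\kappa^{2(k'+|A|)}\sum_m\rho^{2m}\|\alpha_{k'+m+|A|}\|_q^2\leq C_q^2(\kappa/\rho)^{2(k+n)}\|\alpha\|_\DD^2,$$
and similarly for $y$. Since $\sum\|U_{\lambda\nu}\|_2^2=\|U\|_2^2$, the Cauchy--Schwarz inequality gives
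$$\sum_{\gamma,\lambda,\nu}\|x_{\gamma\lambda}\|\,\|U_{\lambda\nu}\|_2\,\|y_{\gamma\nu}\|\leq C_q^2(\kappa/\rho)^{k+l+2n}\|\alpha\|_\DD\|\beta\|_\DD\|U\|_2 .$$
This is the bound for $p=2$. If $U=f\boxtimes g$, then every summand of \eqref{triangle} also has rank at most one across the mark, so its two norms agree. The same inequality therefore gives the bound for $p=1$.
\end{proof}

By the lemma, $L_j[\alpha,\beta]:\XX\to\widehat\XX$ is defined for all $\alpha,\beta\in\DD$, with the same bounds. For $f,g\in\PP$ the operator $L_j[f,g]$ changes the degree by a bounded amount, so it acts continuously on $\widehat\XX$. Associativity and continuity give
\begin{equation}\label{assoc}
L_j[\alpha,\beta]L_j[f,g]=L_j[\alpha f,g\beta],\qquad L_j[f,g]L_j[\alpha,\beta]=L_j[f\alpha,\beta g].
\end{equation}

\subsection{An inversion formula}
Let $\DD\hat\otimes\DD$ be the projective tensor product, regarded as a subspace of the Hilbert tensor product. By Lemma \ref{continuity} there is a continuous map $\EE_j:\DD\hat\otimes\DD\to\widehat\XX$ given by
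\begin{equation}\label{E}
\EE_j(\alpha\boxtimes\beta)=L_j[\alpha,\beta](1\boxtimes1)=\sum q^{j|\alpha''|}[\alpha'',\beta']\;\alpha'\boxtimes\beta'' .
\end{equation}
For $u,v\in\HH^{\otimes m}$ put $\Tr_m(u\boxtimes v)=[\rev u,v]$, where $\rev$ reverses the letters. On words this is the sum over $S_m$ in \eqref{conj}. It extends to nuclear $V\in\XX_{m,m}$, with $|\Tr_mV|\leq\kappa^{2m}\|V\|_1$.

\begin{prop}\label{inversion}
For every $j\geq1$ and $Z\in\DD\hat\otimes\DD$,
\begin{equation}\label{inv}
(\tau\otimes\tau)(Z)=\sum_{m=0}^\infty(-1)^mq^{jm+m(m-1)/2}\,\Tr_m\big(\pr_{m,m}\EE_jZ\big).
\end{equation}
Consequently $\EE_j$ is injective.
\end{prop}
\begin{proof}
By Lemma \ref{continuity}, the $m$-th term has modulus at most $A_0|q|^{m(m+1)/2}(\kappa^2/\rho)^{2m}$ times the projective norm of $Z$. These numbers are summable. Both sides are thus continuous, and we may take $Z=a\boxtimes b$ with $a,b$ words. Both sides vanish if the lengths differ, and both equal $1$ if $a=b=1$. If the common length is $n\geq1$, then by \eqref{E} and \eqref{duality} the right side is
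$$q^{jn}\Big[\sum_{m=0}^n(-1)^mq^{m(m-1)/2}(\rev\otimes1)\Delta_{m,n-m}a,\;b\Big]
=q^{jn}\sum_{S\subseteq\{1,\dots,n\}}(-1)^{|S|}q^{\inv(\sigma_S)}[\sigma_Sa,b].$$
Here $\sigma_S$ lists the positions in $S$ in decreasing order, followed by the other positions in increasing order. Adding $1$ to $S$ or removing it does not change $\sigma_S$, so the sum is zero. This proves \eqref{inv}.

Suppose that $Z=\sum_k\alpha^k\boxtimes\beta^k$ and $\EE_jZ=0$. For $f,g\in\PP$, \eqref{assoc} gives $\EE_j(\sum_kf\alpha^k\boxtimes\beta^kg)=0$. By \eqref{inv}, $\sum_k\tau(f\alpha^k)\tau(\beta^kg)=0$. Since $f$ and $g$ are arbitrary, $Z=0$.
\end{proof}

\begin{rmk}
For $j=1$ and $\dim\HH<\infty$, \eqref{inv} is a reformulation of \eqref{conj}. The cancellation in the proof is the usual antipode identity of the braided tensor algebra.
\end{rmk}

\section{Computation of the Kernel of $L_j[\alpha,\beta]$}
Throughout this section $\alpha$ and $\beta$ are fixed nonzero elements of $\DD$.

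\subsection{A parametrix}
A \emph{prefix operator} on $\bigoplus_k\HH^{\otimes k}$ is a finite sum of operators $F\otimes1$, where $F$ has finite rank on some $\HH^{\otimes i}$ and acts on the first $i$ letters. Words with fewer than $i$ letters are sent to zero by $F\otimes1$. \emph{Suffix operators} are defined in the same way using the last letters. Given a prefix operator $\pi$ and a suffix operator $\pi'$, put
\begin{equation}\label{Psi}
\Psi_j=\big(L_j[\alpha,\beta],\ \pi\boxtimes1,\ 1\boxtimes\pi'\big):\XX\to\widehat\XX^{\,3}.
\end{equation}
A map $Q:\widehat\XX^{\,3}\to\XX_n$ is called regular if it consists of some $\pr_N$ followed by a regular operator $\XX_N^3\to\XX_n$. We say that $\Psi_j$ is \emph{left invertible on $\XX_n$} if $Q\Psi_j=1$ on $\XX_n$ for a regular $Q$.

\begin{lem}\label{parametrix}
Let $n\geq0$. If $n\geq1$, assume that $\Psi_j$ is left invertible on $\XX_{n-1}$ for all $j\geq1$. Then the following hold for all $j\geq1$.
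\begin{enumerate}[a)]
\item The kernel of $\Psi_j$ in $\XX_n$ is finite dimensional and consists of nuclear tensors.
\item If this kernel is zero, then $\Psi_j$ is left invertible on $\XX_n$.
\end{enumerate}
\end{lem}
\begin{proof}
1) \emph{Truncation.} Choose finite rank projections $p_d$ of $H$ increasing to $1$. Define $\Psi_j^d$ by replacing $\alpha_k,\beta_k$ with $p_d^{\otimes k}\alpha_k,p_d^{\otimes k}\beta_k$, and each finite rank operator $F$ in $\pi,\pi'$ with $p_d^{\otimes i}Fp_d^{\otimes i}$. The truncations of $\alpha,\beta$ converge in $\DD$, and those of $F$ converge in norm. By Lemma \ref{continuity}, for all $j,m,N$,
\begin{equation}\label{trunc}
\big\|\pr_N(\Psi_j-\Psi_j^d)\big|_{\XX_m}\big\|_\reg\longrightarrow0\qquad(d\to\infty).
\end{equation}

2) \emph{Triangular form.} Call a letter \emph{old} if it lies in $p_d\HH$ and \emph{new} if it lies in $(1-p_d)\HH$. A marked word in such letters can be written uniquely as
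$$(u\otimes\tilde u)\boxtimes(\tilde v\otimes v),$$
where $u,v$ consist of old letters, $\tilde u$ is empty or begins with a new letter, and $\tilde v$ is empty or ends with a new letter. We call $u\boxtimes v$ the \emph{outer part} and $(\tilde u,\tilde v)$ the \emph{core}. Let $\Pi_c$ be the projection onto the words with core length $|\tilde u|+|\tilde v|=c$. On each $\XX_N$ it is a sum of boundedly many operators $A\boxtimes B$ with $A,B$ projections. So its regular norm is bounded independently of $d$. The space $\Pi_0\XX_n$ is finite dimensional and consists of nuclear tensors.

We claim that $\Pi_{c'}\Psi_j^d\Pi_c=0$ for $c'>c$, and that $\Pi_c\Psi_j^d\Pi_c$ applies $\Psi^d_{j+c}$ to the outer part and fixes the core. The truncated prefix and suffix operators act only on the outer part, so the claim is clear for them. For the first component use \eqref{triple}. New letters are never contracted, while the surviving letters of the truncated $\alpha$ and $\beta$ are old and are placed at the two ends. Hence the core can change only by losing letters. In the terms where it loses none, $\tilde u\otimes e_0^{\otimes j}\otimes\tilde v$ is a block of $j+c$ consecutive uncontracted letters. The weights in \eqref{triple} depend on this block only through its length, which proves the claim.

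3) \emph{Inverting the diagonal.} Fix $j$, and let $1\leq c\leq n$. By assumption $\Psi_{j+c}$ is left invertible on $\XX_{n-c}$. By \eqref{trunc} and a Neumann series, $\Psi^d_{j+c}$ has a left inverse $Q^d_c$ on $\XX_{n-c}$ for all large $d$. Its regular norm, and the degree $N$ through which it factors, are bounded independently of $d$. Let $B_c$ be the map which applies $\Pi_c$ and then applies $\Pi_0Q_c^d$ to the outer part. The two halves of the core play the role of the auxiliary spaces $\KK,\KK'$. Thus $B_c:\widehat\XX^{\,3}\to\XX_n$ is regular, again uniformly in $d$.

Put $B=\sum_{c=1}^nB_c$. By 2), on $\XX_n$ we have
$$B\Psi_j^d=(1+S)(1-\Pi_0),\qquad S=\sum_{1\leq c'<c\leq n}B_{c'}\Psi_j^d\Pi_c .$$
Since $S$ lowers the core length, $(1+S)^{-1}=\sum_{i=0}^n(-S)^i$ has regular norm bounded independently of $d$. By \eqref{trunc}, we can fix $d$ so large that
$$(1+S)^{-1}B\Psi_j=1-\Pi_0+R,\qquad\|R\|_\reg<1 .$$
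With $Q=(1+R)^{-1}(1+S)^{-1}B$ we obtain
$$Q\Psi_j=1-K\quad\text{on }\XX_n,\qquad K=(1+R)^{-1}\Pi_0 .$$
The range of $K$ is finite dimensional and consists of nuclear tensors, because $(1+R)^{-1}$ is regular. It contains the kernel of $\Psi_j$, which proves a). For $n=0$ this holds with $Q=0$ and $K=1$.

4) Suppose that $\Psi_j$ is injective on $\XX_n$. Then the functionals $\psi\circ\pr_N\Psi_j$, with $N\geq0$ and $\psi\in(\XX_N^3)^*$, form a dense subspace of the Hilbert space $\XX_n^*$. By \eqref{rankone} there is a regular finite rank map $K'$ with $\|K-K'\Psi_j\|_\reg<1$. So $(Q+K')\Psi_j$ has a regular inverse on $\XX_n$, which proves b).
\end{proof}

\subsection{The annihilators of $\alpha$ and $\beta$}
Consider the right ideal and the left ideal
$$I=\{f\in\PP:\alpha f=0\},\qquad J=\{f\in\PP:f\beta=0\}.$$
Let $I_n=\{f_n:f\in I\cap\PP_n\}\subseteq\HH^{\otimes n}$ be the space of leading terms, and define $J_n$ in the same way. Since $\alpha,\beta\ne0$, we have $I_0=J_0=0$.

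\begin{prop}\label{kernel}
\begin{enumerate}[a)]
\item There are finite dimensional subspaces $V_i,V_i'\subseteq\HH^{\otimes i}$, $i\geq1$, giving orthogonal decompositions
$$I_n=\bigoplus_{i=1}^nV_i\otimes\HH^{\otimes(n-i)},\qquad J_n=\bigoplus_{i=1}^n\HH^{\otimes(n-i)}\otimes V_i'$$
for all $n$. In particular $I_n$ and $J_n$ are closed.
\item If $U\in\XX_n$ and $L_j[\alpha,\beta]U=0$, then $U_{a,b}\perp I_a^\perp\boxtimes J_b^\perp$ whenever $a+b=n$.
\end{enumerate}
\end{prop}
\begin{proof}
Once a) is known up to degree $n$, let $\pi_n$ be the prefix operator formed from the projections onto $V_1,\dots,V_n$. On $\HH^{\otimes k}$, $k\leq n$, it is the projection onto $I_k$. Define $\pi_n'$ similarly, and write $\Psi_{j,n}$ for the corresponding operator \eqref{Psi}. We prove by induction on $n$ that a) holds up to degree $n$ and that every $\Psi_{j,n}$ is left invertible on $\XX_n$. For $n=0$, a) is trivial and we begin at step 2).

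1) Let $n\geq1$. By \eqref{leading} and the induction hypothesis, $I_n$ contains the closed subspace $I_{n-1}\otimes\HH$. Let $V_n$ be its orthogonal complement in $I_n$. Given $v\in V_n$, choose $f\in I\cap\PP_n$ with $f_n=v$. Subtracting elements of $I$ of degrees $n-1,\dots,1$ in turn, we may assume that $\pi_{n-1}f=0$. By \eqref{assoc},
$$L_j[\alpha,\beta](f\boxtimes1)=L_j[\alpha f,\beta](1\boxtimes1)=0 .$$
So $f\boxtimes1$ lies in the kernel of $\Psi_{j,n-1}$ in $\XX_n$, which is finite dimensional by Lemma \ref{parametrix}. Hence $\dim V_n<\infty$. The argument for $V_n'$ is symmetric.

2) The operators $\Psi_{j,n}$ and $\Psi_{j,n-1}$ agree on $\XX_{n-1}$, so Lemma \ref{parametrix} applies to $\Psi_{j,n}$. It remains to show that $\Psi_{j,n}$ is injective on $\XX_n$. Suppose that $U\ne0$ lies in its kernel, and let $U^{\rm top}$ be its nonzero part of highest total degree. By the lemma, $U$ is nuclear. On nuclear tensors in $\XX_n$, the map $\EE_j-1$ preserves nuclearity and lowers the total degree. Hence $U=\EE_jZ$ for a nuclear $Z\in\XX_n$ with $Z^{\rm top}=U^{\rm top}$.

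Define $A,B:\PP_n\to\DD$ by $Af=\alpha f$ and $Bg=g\beta$. By \eqref{assoc},
$$0=L_j[\alpha,\beta]\EE_jZ=\EE_j\big((A\boxtimes B)Z\big).$$
Proposition \ref{inversion} now gives $(A\boxtimes B)Z=0$.

Choose linear maps $V_i\ni v\mapsto\hat v\in I\cap\PP_i$ with $\hat v_i=v$. Define a bounded operator $\Lambda$ on $\PP_n$ by $\Lambda=1$ on $\ker\pi_n$ and $\Lambda(v\otimes w)=\hat vw$ for $v\in V_i$. By \eqref{leading}, $\Lambda-1$ lowers the degree, so $\Lambda$ is invertible. The operator $A\Lambda$ vanishes on the range of $\pi_n$. It is injective on $\ker\pi_n$, since the leading term of an element of $I\cap\ker\pi_n$ lies in some $I_k\cap I_k^\perp$. Define $\Lambda'$ symmetrically, and put $Z'=(\Lambda\boxtimes\Lambda')^{-1}Z$.

A tensor product of injective Hilbert space operators is injective. So $(A\Lambda\boxtimes B\Lambda')Z'=0$ implies
$$\big((1-\pi_n)\boxtimes(1-\pi_n')\big)Z'=0 .$$
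The top part of $Z'$ is $U^{\rm top}$. The projection in the last display preserves degrees, and it fixes $U^{\rm top}$ because $\Psi_{j,n}U=0$. Thus $U^{\rm top}=0$, a contradiction. This completes the induction.

3) We prove b). For $v\in V_i$ and $U'\in\XX_{a-i,b}$, the tensor $L_j[\hat v,1]U'$ is killed by $L_j[\alpha,\beta]$, and it equals $v\otimes U'$ up to terms of lower total degree. By a) and symmetry, every element of $I_a\boxtimes\HH^{\otimes b}+\HH^{\otimes a}\boxtimes J_b$ therefore agrees with an element of $\ker L_j[\alpha,\beta]$ up to terms of lower degree. Subtract such elements from $U$, in decreasing order of degree, until every component lies in $I_a^\perp\boxtimes J_b^\perp$. The result is killed by $\Psi_{j,n}$, so it is zero. For $a+b=n$, its component is the projection of $U_{a,b}$ onto $I_a^\perp\boxtimes J_b^\perp$.
\end{proof}

\section{Absolute Continuity in the Finite Chaos}
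\subsection{The gradient and its critical elements}
For a unit vector $h\in H$, define a continuous map $\nabla_h:\DD\to\widehat\XX$ by
$$(\nabla_h\alpha)_{a,b}=\big(1^{\otimes a}\otimes\langle h,\cdot\rangle\otimes1^{\otimes b}\big)\alpha_{a+b+1}.$$
For $f\in\PP$, the element $W_1(\nabla_hf)$ is the derivative at $t=0$ of the image of $f$ under the automorphism which rotates $h$ towards $e_0$ by the angle $t$. Hence
\begin{equation}\label{leibniz}
\nabla_h(fg)=L_1[1,g]\nabla_hf+L_1[f,1]\nabla_hg,\qquad f,g\in\PP.
\end{equation}
If $Y\in M_N(\PP)$ is self-adjoint and $R(z)=(z-Y)^{-1}$, then for $z\notin\RR$,
\begin{equation}\label{resolvent}
\nabla_hR_{kl}(z)=\sum_{m,n}L_1[R_{km}(z),R_{nl}(z)]\,\nabla_hY_{mn}.
\end{equation}
For $|z|>\|Y\|$ this follows from \eqref{leibniz}, Lemma \ref{continuity} and the Neumann series. It extends to both half-planes because every coordinate of both sides is analytic.

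\begin{prop}\label{critical}
Let $\alpha,\beta\in\DD$ be nonzero, with annihilators $I,J$ as above. Let $f\in\PP_n$ satisfy $L_1[\alpha,\beta]\nabla_hf=0$ for all $h$. Then $f$ is a finite sum
$$f=\lambda+\sum_kg_kw_kg_k',\qquad\lambda\in\CC,\quad w_k\in\PP,\quad g_k\in I\cap\PP_{n-1},\quad g_k'\in J\cap\PP_{n-1}.$$
\end{prop}
\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. For $0\leq a\leq n$, consider the closed subspaces $\mathcal I_a=I_a\otimes\HH^{\otimes(n-a)}$ and $\mathcal J_a=\HH^{\otimes a}\otimes J_{n-a}$ of $\HH^{\otimes n}$. The first family increases from $\mathcal I_0=0$, and the second decreases to $\mathcal J_n=0$. Proposition \ref{kernel} b), applied to $\nabla_hf\in\XX_{n-1}$ for all $h$, gives
$$f_n\perp I_a^\perp\otimes\HH\otimes J_{n-1-a}^\perp,\qquad0\leq a\leq n-1 .$$
Let $u_a$ be the projection of $f_n$ onto $\mathcal I_a$. Then $f_n-u_a\in\mathcal J_{a+1}$, and in particular $u_0=0$ and $u_{n-1}=f_n$. For $1\leq a\leq n-1$,
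$$u_a-u_{a-1}=(f_n-u_{a-1})-(f_n-u_a)\in\mathcal I_a\cap\mathcal J_a=I_a\otimes J_{n-a}.$$
By Proposition \ref{kernel} a), $f_n$ is therefore a \emph{finite} sum of tensors $v\otimes w\otimes v'$, with $v\in V_i$, $v'\in V'_{i'}$ and $1\leq i,i'\leq n-1$.

Lift $v$ and $v'$ to $g\in I\cap\PP_i$ and $g'\in J\cap\PP_{i'}$. By \eqref{leibniz} and \eqref{assoc},
$$L_1[\alpha,\beta]\nabla_h(gwg')=L_1[\alpha,wg'\beta]\nabla_hg+L_1[\alpha g,\beta]\nabla_h(wg')=0 .$$
Subtracting these products from $f$ thus leaves an element of $\PP_{n-1}$ which still satisfies the hypothesis.
\end{proof}

\subsection{Absence of atoms}
For $q=0$ the next statement is due to Mai \cite{Ma15}. As in \cite{CS16,MSW17,Ma15}, we argue by lowering the degree.

\begin{cor}\label{atoms}
Every nonzero $f\in\PP$ has trivial kernel.
\end{cor}
\begin{proof}
Let $f$ be a counterexample of least degree $n$, so that $n\geq1$. Let $e,e'\in M$ be the projections onto $\ker f^*$ and $\ker f$. They have the same trace, so both are nonzero. Take $Y=\left(\begin{smallmatrix}0&f\\f^*&0\end{smallmatrix}\right)$. As $\varepsilon\downarrow0$, we have $i\varepsilon R(i\varepsilon)\to\operatorname{diag}(e,e')$ in $L^2$, and hence entrywise in $\DD$. Multiply the $(1,2)$ entry of \eqref{resolvent} by $(i\varepsilon)^2$ and pass to the limit. This gives $L_1[e,e']\nabla_hf=0$ for all $h$. Since $f$ is not a scalar, Proposition \ref{critical} yields a nonzero $g'\in\PP_{n-1}$ with $g'e'=0$. This contradicts the choice of $f$.
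\end{proof}

\subsection{Critical values}
The following lemma is an instance of Cohn's weak algorithm \cite{Co06}. We include the short proof.

\begin{lem}\label{free}
As an abstract unital algebra over $\CC$, the finite chaos $\PP$ is free.
\end{lem}
\begin{proof}
For $n\geq1$, let $D_n\subseteq\HH^{\otimes n}$ be the algebraic span of the tensors $u\otimes v$ with $u\in\HH^{\otimes a}$, $v\in\HH^{\otimes(n-a)}$ and $0<a<n$. Let $\mathcal B_n$ be a Hamel basis of an algebraic complement of $D_n$, and put $\mathcal B=\bigcup_n\mathcal B_n$. By induction on the degree, the concatenations $b_1\otimes\dots\otimes b_r$ with $b_i\in\mathcal B$ span every $\HH^{\otimes n}$.

Consider a finite relation $\sum_{b\in\mathcal B}b\otimes w_b=0$ in $\HH^{\otimes n}$. Suppose that some $w_{b_0}\ne0$, and take $b_0$ of largest possible degree $k$. Apply to the last $n-k$ letters a bounded functional $\phi$ with $\phi(w_{b_0})\ne0$. We get $\sum_{b\in\mathcal B_k}\phi(w_b)b\in D_k$, which is impossible. So all $w_b$ vanish, and by induction on $n$ the concatenations are linearly independent. By \eqref{leading}, the products $b_1\cdots b_r$, $r\geq0$, form a Hamel basis of $\PP$.
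\end{proof}

We will use one fact about fields \cite[Chapter VIII, \S5]{La02}. If $\Bbbk$ is a subfield of $\CC$ and $s\in\CC$ is transcendental over $\Bbbk$, there is an additive map $\delta:\CC\to\CC$ with
\begin{equation}\label{delta}
\delta(\lambda\lambda')=\delta(\lambda)\lambda'+\lambda\delta(\lambda'),\qquad\delta|_\Bbbk=0,\qquad\delta(s)=1 .
\end{equation}

\begin{proof}[Proof of Theorem A]
Let $\mu$ be the distribution of $Y$. By \eqref{L1}, the map $\phi\mapsto\phi(Y)$ extends to a bounded operator $L^1(\mu)\to\DD$. Hilbert spaces have the Radon--Nikodym property, so there is a bounded measurable function $t\mapsto\omega_t\in\DD$ with $\phi(Y)=\int\phi(t)\omega_t\,d\mu(t)$. In particular $R(z)=G_\omega(z)$. By Corollary \ref{vpolt}, for $\mu_\sing$-almost every $s$ the points $z_n=s+i/n$ satisfy
$$|G(z_n)|\to\infty,\qquad R(z_n)/G(z_n)\to\omega_s\quad\text{in }\DD .$$
Fix such an $s$. Divide the identities $\tau(R(z))=G(z)$ and $R(z)(z-Y)=1$ by $G(z)$, and divide \eqref{resolvent} by $G(z)^2$. In the limit we obtain
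$$\tau(\omega_s)=1,\qquad\omega_s(Y-s)=0,\qquad L_1[\omega_s,\omega_s]\nabla_hY=0\quad\text{for all }h .$$
Apply Proposition \ref{critical} to $f=Y-s$ and $\alpha=\beta=\omega_s$. Since $f\in I$, the constant $\lambda$ lies in $I$ and is zero. So we have a finite sum
\begin{equation}\label{factor}
Y-s=\sum_kg_kg_k',\qquad g_k\in I,\quad g_k'\in J .
\end{equation}

By Lemma \ref{free}, $Y$ is a polynomial in a set of free generators of $\PP$, which we fix independently of $s$. Let $\Bbbk$ be the countable field generated by its coefficients. Suppose that $s$ is transcendental over $\Bbbk$, and take $\delta$ as in \eqref{delta}. Applying $\delta$ to the coefficients of polynomials defines a derivation of the ring $\PP$ with $\delta(Y)=0$. Then \eqref{factor} gives
$$-1=\sum_kg_k\,\delta(g_k')+\sum_k\delta(g_k)\,g_k'\in I+J .$$
But the functional $f\mapsto\tau(\omega_sf)=\tau(f\omega_s)$ vanishes on $I$ and on $J$, and its value at $1$ is $1$. Hence $s$ is algebraic over $\Bbbk$.

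So $\mu_\sing$ is carried by a countable set. By Corollary \ref{atoms}, $\mu$ has no atoms, and therefore $\mu_\sing=0$.
\end{proof}

\begin{rmk}
The statement for $q=1$ is Shigekawa's theorem. It fails for $q=-1$, where the element $\sum_k3^{-k}\,i\,W(e_{2k-1}\otimes e_{2k})$ is a weighted sum of independent signs and has a Cantor distribution.
\end{rmk}

\section{Absolute Continuity via Conjugate Systems}
\subsection{Weighted conjugate variables}
Now let $(M,\tau)$ be any von Neumann algebra with a faithful normal tracial state, and let $X_1,\dots,X_d\in M$ be self-adjoint. We write $\partial_ip=\sum a\otimes b$ for the free difference quotient of $p\in\CC\langle x\rangle=\CC\langle x_1,\dots,x_d\rangle$. For a monomial, the sum runs over the factorizations $p=ax_ib$. Polynomials inside $\tau$ are evaluated at $X$.

We say that $w\in M$ is an \emph{admissible weight} for $X_i$ if there is $\Xi\in L^2(M)$ with
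\begin{equation}\label{SD}
\sum\tau(aw)\,\tau(wb)=\tau(\Xi\,p)\qquad\text{for all }p\in\CC\langle x\rangle .
\end{equation}
Finite free Fisher information means that $w=1$ is admissible for every $i$.

\begin{lem}\label{weights}
If the $X_i$ are free with absolutely continuous distributions, then for each $i$ there are admissible weights converging to $1$ in $L^2(M)$.
\end{lem}
\begin{proof}
Let $\varrho$ be the density of $X_i$. For $r\geq1$ put $\chi=1_{\{\varrho\leq r\}}$, $w=\chi(X_i)$ and $g=\chi\varrho$. Then $w\to1$ in $L^2$ as $r\to\infty$. Since $g\in L^2(\RR)$, the function $\tilde g(s)=\mathrm{p.v.}\int g(t)(s-t)^{-1}dt$ is in $L^2(\RR)$. As $\chi\varrho\leq r$, it follows that $\Xi=2(\chi\tilde g)(X_i)\in L^2(M)$. For $p\in\CC[x_i]$, the left side of \eqref{SD} is
$$\iint\frac{p(s)-p(t)}{s-t}\,g(s)g(t)\,ds\,dt=2\int p\,g\,\tilde g\,ds=\tau(\Xi p).$$

It remains to consider alternating products $p=p_1\cdots p_m$ of centred one-variable polynomials, other than a single factor in $x_i$. Such a product is orthogonal to $L^2(W^*(X_i))$, so the right side of \eqref{SD} vanishes. If $m=1$, then $\partial_ip=0$. If $m\geq2$, each term on the left has the form $\tau(p_1\cdots p_{k-1}y)\,\tau(y'p_{k+1}\cdots p_m)$, with $p_k\in\CC[x_i]$ and $y,y'\in W^*(X_i)$. By freeness, the first factor vanishes if $k>1$ and the second vanishes if $k<m$.
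\end{proof}

\subsection{The singular part of a matrix polynomial}
\begin{thm}\label{algebraic}
Suppose that for each $i$ there are admissible weights converging to $1$ in $L^2(M)$. Let $P\in M_N(\CC\langle x\rangle)$ be self-adjoint, and let $\mu$ be the distribution of $P(X)$ for $\operatorname{tr}_N\otimes\tau$. Then $\mu_\sing$ is carried by the numbers which are algebraic over the field $\Bbbk$ generated by the coefficients of $P$.
\end{thm}
\begin{proof}
1) Let $e(\cdot)$ be the spectral measure and $R(z)$ the resolvent of $P(X)$. For $y\in L^1(M)$, the complex measure $\tau(e(\cdot)_{kl}\,y)$ is absolutely continuous with respect to $\mu$ and has total variation at most $\tau(|y|)$. Call its density $s\mapsto\omega^s_{kl}(y)$. By Theorem \ref{polt}, for each $y$,
\begin{equation}\label{limit}
\frac{\tau(R_{kl}(s+i\varepsilon)\,y)}{G(s+i\varepsilon)}\longrightarrow\omega^s_{kl}(y)\qquad\text{for }\mu_\sing\text{-almost every }s .
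\end{equation}

Fix $i$, an admissible weight $w$ for $X_i$, and monomials $A,B$. Below, $\sum_{(i)}$ denotes the sum over $m,n$ and over the terms $a\otimes b$ of $\partial_iP_{mn}$. Apply \eqref{SD} to $A(P^r)_{kl}B$, multiply by $z^{-r-1}$ and sum over $r\geq0$. The term with $\Xi$, and the terms in which $A$ or $B$ is differentiated, are linear in $R_{kl}(z)$. Hence there is $y\in L^1(M)$, independent of $z$, such that
$$\sum\nolimits_{(i)}\tau\big(R_{km}(z)\,awA\big)\,\tau\big(R_{nl}(z)\,Bwb\big)=\tau\big(R_{kl}(z)\,y\big).$$
This holds for large $|z|$, and by analyticity for all $z\notin\RR$. Dividing by $G(z)^2$ and using \eqref{limit}, we get $\sum_{(i)}\omega^s_{km}(awA)\,\omega^s_{nl}(Bwb)=0$ almost everywhere for $\mu_\sing$. As $w\to1$, each factor converges in $L^1(\mu)$, and so almost everywhere along a subsequence.

There are only countably many monomials. So for $\mu_\sing$-almost every $s$ we obtain linear functionals $\omega_{kl}=\omega_{kl}^s$ on $\CC\langle x\rangle$ such that, for all $A,B,i,k,l$,
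\begin{equation}\label{crit}
\sum\nolimits_{(i)}\omega_{km}(aA)\,\omega_{nl}(Bb)=0 .
\end{equation}
In the same way, the resolvent equations and $(\operatorname{tr}_N\otimes\tau)(R)=G$ give
\begin{equation}\label{eigen}
\sum_m\omega_{km}\big((P-s)_{mn}A\big)=0,\qquad\sum_n\omega_{nl}\big(B(P-s)_{mn}\big)=0,\qquad\sum_k\omega_{kk}(1)=N .
\end{equation}

2) Fix such an $s$. The $N$-tuples $\phi$ of linear functionals on $\CC\langle x\rangle$ form a left $\CC\langle x\rangle$-module under $(b\phi)_l(B)=\phi_l(Bb)$. Let $\mathcal V$ be the submodule generated by the tuples $\eta_n=(\omega_{n1},\dots,\omega_{nN})$, and put $\xi_m(\phi)=\phi_m(1)$. Since $\xi_m(aA\eta_k)=\omega_{km}(aA)$, equations \eqref{crit} and \eqref{eigen} say that for all $v\in\mathcal V$,
\begin{gather}
\sum\nolimits_{(i)}\xi_m(av)\,b\eta_n=0,\label{crit2}\\
\sum_m\xi_m\big((P-s)_{mn}v\big)=0,\qquad\sum_n(P-s)_{mn}\eta_n=0,\qquad\sum_m\xi_m(\eta_m)=N.\label{eigen2}
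\end{gather}
For any linear map $L:\mathcal V\to\mathcal V$, replace $v$ by $Lv$ in \eqref{crit2} and take the trace of the resulting finite rank operator. This gives
\begin{equation}\label{crit3}
\sum\nolimits_{(i)}\xi_m(aLb\eta_n)=0 .
\end{equation}

3) Suppose that $s$ is transcendental over $\Bbbk$, and take $\delta$ as in \eqref{delta}. Let $D:\mathcal V\to\mathcal V$ apply $\delta$ to the coordinates in a Hamel basis. Then $D$ is additive and $D(\lambda v)=\delta(\lambda)v+\lambda Dv$. So the commutators $L_i=Dx_i-x_iD$ are $\CC$-linear. Since $\delta$ kills the coefficients of $P$ and $\delta(s)=1$, the Leibniz rule gives
$$\sum_{m,n}\xi_m\Big(\big(D(P-s)_{mn}-(P-s)_{mn}D\big)\eta_n\Big)=\sum_i\sum\nolimits_{(i)}\xi_m(aL_ib\eta_n)-\sum_m\xi_m(\eta_m).$$
The left side is $0$ by \eqref{eigen2}. The right side is $-N$ by \eqref{crit3} and \eqref{eigen2}. This contradiction shows that $s$ is algebraic over $\Bbbk$.
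\end{proof}

\begin{proof}[Proof of Theorem B]
By Lemma \ref{weights}, Theorem \ref{algebraic} applies under either hypothesis. So the singular part is carried by a countable set. For $N=1$ and non-constant $P$ there are no atoms, by \cite{CS16,MSW17} under the first hypothesis and by \cite{SS15} under the second.
\end{proof}

\begin{cor}
Every non-constant self-adjoint polynomial in $X$ has an absolutely continuous distribution in each of the following cases.
\begin{enumerate}[a)]
\item $X_i=X_T(e_i)$ are the twisted Gaussians attached to a basis of a finite dimensional real Hilbert space, with trivial modular operator and a braided, crossing symmetric twist $T$ with $\|T\|<1$.
\item $X_i=Z_i+\sqrt t\,S_i$, where $t>0$, $Z$ is any bounded self-adjoint tuple and $S$ is a free semicircular family free from $Z$.
\item $X$ is bounded and satisfies the Schwinger--Dyson equation for a polynomial potential, which need not be convex.
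\end{enumerate}
\end{cor}
\begin{proof}
A conjugate system exists in case a) by the main theorem of \cite{Ya23}, and in case b) by \cite{Vo98}. In case c) it is the cyclic gradient of the potential.
\end{proof}

\begin{rmk}
Finite free Fisher information cannot be weakened to finite free entropy in Theorem B, since the Cantor measure has finite logarithmic energy. Our proofs are qualitative and give no bounds on the densities.
\end{rmk}

\end{document}
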